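\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Torsion in class groups of number fields of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
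Under the Generalized Riemann Hypothesis, Ellenberg and Venkatesh saved a power of the discriminant $D$ over the trivial bound for the $\ell$-torsion in the class group of a number field of fixed degree. Their saving disappears as the degree grows. Assuming the Riemann Hypothesis for Hecke $L$-functions, we prove a bound in which neither the exponent nor the constant depends on the degree, and which remains effective in towers of bounded root discriminant. For example, the $2$-torsion is $O(D^{0.37})$ for every number field, with an absolute constant.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $K$ be a number field of degree $n\geq 2$, let $D$ be the absolute value of its discriminant, and let $\Cl_K$ be its class group. For an integer $\ell\geq 2$ we write $\Cl_K[\ell]$ for the subgroup of classes killed by $\ell$. If $\kappa_K$ is the residue of the Dedekind zeta function at $s=1$, then the class number formula and a lower bound for the regulator give the \emph{trivial bound}
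\begin{equation}\label{E:trivial}
|\Cl_K[\ell]|\leq |\Cl_K|\ll \kappa_K D^{1/2}.
\end{equation}

When $n$ is fixed, the left-hand side is expected to be $O_{n,\ell,\eps}(D^{\eps})$; see Brumer and Silverman \cite{BS} and Duke \cite{Duke}. Building on an idea of Soundararajan \cite{Sound}, Ellenberg and Venkatesh \cite{EV} showed under the Generalized Riemann Hypothesis that
\begin{equation}\label{E:EV}
|\Cl_K[\ell]|\ll_{n,\ell,\eps} D^{\frac12-\frac{1}{2\ell(n-1)}+\eps}.
\end{equation}
Much subsequent work has weakened the hypothesis in (\ref{E:EV}), or removed it for most fields in a family \cite{EPW,PTBW,LOS,FSW}. Ellenberg \cite{Ell} proposed improving the exponent by counting generators of small height, and improvements on average or for special fields were obtained by Widmer \cite{W18,W26}, Frei and Widmer \cite{FW}, and Wang \cite{Wang}. For $\ell=2$, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ} proved unconditionally that the exponent $\frac12-\frac1{2n}+\eps$ is admissible.

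The problem is of a different nature when the degree is allowed to grow, as it does for cyclotomic fields or in a class field tower. Hajir \cite{Hajir} constructed unramified towers in which the $\ell$-rank of the class group grows linearly with the degree, so a bound valid for all number fields must involve a positive power of $D$. The question is whether any fixed power of $D$ can be saved in (\ref{E:trivial}). The results above do not answer it. The bound (\ref{E:EV}) and that of \cite{BSTTTZ} save only a fixed power of the root discriminant $D^{1/n}$, which is constant in an unramified tower, and their implied constants depend on $n$.

We show that the answer is yes under the Generalized Riemann Hypothesis. Throughout, GRH means the Riemann Hypothesis for the $L$-functions of all unitary Hecke characters.

\begin{theorem}\label{T:main}
Assume GRH. For every $\ell\geq2$, every $\eps>0$ and every number field $K\neq\Q$,
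\begin{equation*}
|\Cl_K[\ell]|\ll_{\ell,\eps} c_\ell^{\,n}\,\kappa_K\, D^{\frac12-\frac1{2\ell}+\eps},
\qquad\text{where}\quad c_\ell=2\,(2\pi e)^{-\frac12+\frac1{2\ell}}<1 .
\end{equation*}
The implied constant does not depend on $K$ or on its degree.
\end{theorem}

\begin{remark}
The theorem is conditional, and its hypothesis involves Hecke characters of infinite order, which are not needed for (\ref{E:EV}). It does not prove the conjectural bound $D^{\eps}$ in fixed degree.
\end{remark}

The residue $\kappa_K$ is negligible once the root discriminant is large, and this gives the following.

\begin{theorem}\label{T:large}
Assume GRH. For every $\ell\geq 2$ and $\eps>0$ there is a constant $\Delta_0$ such that
\begin{equation*}
|\Cl_K[\ell]|\leq D^{\frac12-\frac1{2\ell}+\eps}
\end{equation*}
for every number field with $D^{1/n}\geq\Delta_0$. In particular, this inequality holds for all but finitely many abelian number fields, all degrees taken together.
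\end{theorem}

For small $\ell$ we can dispose of the residue with no restriction on the field.

\begin{theorem}\label{T:absolute}
Assume GRH. For every number field we have, with absolute implied constants,
\begin{equation*}
|\Cl_K[2]|\ll D^{0.37},\quad |\Cl_K[3]|\ll D^{0.45},\quad |\Cl_K[5]|\ll D^{0.48},\quad |\Cl_K[7]|\ll D^{0.495}.
\end{equation*}
\end{theorem}

For large $\ell$ and fields of moderate root discriminant, our estimate for $\kappa_K$ is too weak to give an exponent below $\frac12$, and the residue has to be kept.

As in \cite{EV}, we prove a lower bound for the volume of the group of $\ell$-th powers in an Arakelov class group. The argument there separates $\ell$-th powers of primes two at a time, using a lower bound for the height of a generator of $K$, and this is the source of the factor $n-1$. We instead consider exponentially many primes at once. If the group of $\ell$-th powers were small, then the $\ell$-th powers of small primes would supply a typical ideal lattice in it with short vectors in a positive proportion of the residue classes to a large modulus. A volume computation shows that this cannot happen.

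The expansion property of class groups that we use goes back to Jao, Miller and Venkatesan \cite{JMV}, and in the Arakelov setting to de Boer, Ducas, Pellet-Mary and Wesolowski \cite{BDPW}. Our choice of test function is in the spirit of Remak's lower bound for the regulator \cite{Remak}.

Section \ref{S:lattices} reviews ideal lattices and records two volume estimates. Section \ref{S:primes} contains the consequences of GRH that we need, with their dependence on the degree. In Section \ref{S:short} we study short vectors in residue classes and construct the test function. Theorem \ref{T:main} is proved in Section \ref{S:proof}, and Theorems \ref{T:large} and \ref{T:absolute} are deduced from it in Section \ref{S:special}.

\section{Ideal lattices}\label{S:lattices}

Since the dependence on $n$ is the whole issue, we begin by fixing all normalizations. In Sections \ref{S:lattices}, \ref{S:primes} and \ref{S:short}, every implied constant is absolute. We write $\OK$ for the ring of integers of $K$ and $\Delta=D^{1/n}$. Minkowski's bound gives $\Delta\geq\pi/2>3/2$, so that $n\ll\log D$.

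\subsection{Lengths and volumes}
Let $K_\R=K\otimes\R=\prod_v K_v$, the product being over the archimedean places, and let $n_v=[K_v:\R]$. For $x\in K_\R$ put
\begin{equation*}
\|x\|^2=\frac1n\sum_v n_v|x_v|^2,\qquad \N(x)=\prod_v|x_v|^{n_v},
\end{equation*}
where $|\cdot|$ is the usual absolute value. By the inequality of arithmetic and geometric means,
\begin{equation}\label{E:amgm}
\N(x)\leq\|x\|^n .
\end{equation}
Let $dx$ be the measure attached to the Euclidean norm $\sqrt n\,\|x\|$. Then $\OK$ has covolume $\sqrt D$, and the ball $\|x\|\leq1$ has volume
\begin{equation}\label{E:ball}
b_n=\frac{(\pi n)^{n/2}}{\Gamma(n/2+1)}\gg \frac{(2\pi e)^{n/2}}{\sqrt n}.
\end{equation}
We also have $b_n\geq1$.

An \emph{ideal lattice} is a subset $L=x\fa$ of $K_\R$, with $x\in K_\R^\times$ and $\fa$ a nonzero fractional ideal. Its norm is $\N(L)=\N(x)\N(\fa)$ and its covolume is $\N(L)\sqrt D$. Every nonzero $y\in L$ satisfies $\N(y)\geq\N(L)$. The following bound was observed by Bayer-Fluckiger \cite{BF}.

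\begin{lemma}\label{L:voronoi}
An ideal lattice of norm $1$ has a fundamental domain contained in the ball $\|x\|\leq\Delta$.
\end{lemma}

\begin{proof}
Banaszczyk's transference theorem \cite{Ban} states that the covering radius of a Euclidean lattice of rank $n$, multiplied by the length of a shortest nonzero vector of its dual, is at most $n/2$. For the norm $\sqrt n\,\|x\|$, the dual of $L$ is the complex conjugate of $L^{-1}\mathfrak d^{-1}$, where $\mathfrak d$ is the different. By (\ref{E:amgm}), its nonzero vectors have length at least $\sqrt n/\Delta$. Hence the Voronoi cell of $L$ lies in the ball $\|x\|\leq\Delta/2$.
\end{proof}

Let $K_\R^1$ be the group of elements of norm $1$. Writing an element of $K_\R^\times$ as $t^{1/n}x$ with $t>0$ and $x\in K^1_\R$, we normalize the Haar measure $d^1x$ on $K_\R^1$ so that the measure on $K_\R$ is $d^1x\,dt$. For $R\geq1$, let
\begin{equation*}
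\Omega(R)=\{x\in K_\R^1:\|x\|\leq R\},
\end{equation*}
and let $\omega(R)$ be its measure.

\begin{lemma}\label{L:slice}
We have $\omega(R)\leq b_nR^n$ for all $R\geq 1$. Moreover, there is a number $R'$ with $1\leq R'\ll1$ such that $\omega(R')\gg b_n(R')^n/n$.
\end{lemma}

\begin{proof}
Slicing the unit ball according to the norm gives
\begin{equation*}
b_n=\int_0^1\omega(t^{-1/n})\,dt .
\end{equation*}
Since $\omega$ is nondecreasing, the range $t\leq R^{-n}$ yields the first claim.

For the second, note that
\begin{equation*}
\int_{\|x\|\leq1}\N(x)^{-1/2}dx\leq e^n\int_{K_\R}e^{-n\|x\|^2}\N(x)^{-1/2}dx\leq A^n
\end{equation*}
for an absolute constant $A\geq1$, because the second integral is a product of fixed convergent integrals over $\R$ and $\mathbb C$. Put $R_0=4A^2$. The part of the unit ball on which $\N(x)<R_0^{-n}$ then has volume at most $2^{-n}\leq b_n/2$. Therefore
\begin{equation*}
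\int_{R_0^{-n}}^1 t\,\omega(t^{-1/n})\,\frac{dt}{t}\geq \frac{b_n}2,
\end{equation*}
and some $t$ in this range satisfies $t\,\omega(t^{-1/n})\geq b_n/(2n\log R_0)$. We take $R'=t^{-1/n}$.
\end{proof}

\subsection{Marked lattices}\label{S:marked}
The ideal lattices of norm $1$ form a compact abelian Lie group $G$ under multiplication, which fits in an exact sequence
\begin{equation*}
1\to K_\R^1/\OK^\times\to G\to\Cl_K\to1 .
\end{equation*}
We give $G$ the Haar measure that agrees locally with $d^1x$. The class number formula then reads $\vol(G)=\kappa_K\sqrt D$.

\begin{definition}
Let $\fm$ be a nonzero ideal of $\OK$. A \emph{marked lattice} is a pair $(L,a)$, where $L\in G$ and $a$ is a generator of the $\OK/\fm$-module $L/\fm L$. We denote the group of marked lattices by $G_\fm$.
\end{definition}

The map $G_\fm\to G$ is surjective with kernel $(\OK/\fm)^\times$. With the same local normalization of the measure, we have
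\begin{equation}\label{E:volG}
\vol(G_\fm)\leq\N(\fm)\,\kappa_K\sqrt D .
\end{equation}
For $x\in K_\R^1$, and for an integral ideal $\fn$ prime to $\fm$, we define
\begin{equation*}
[x]=(x\OK,\,x),\qquad [\fn]=\big(\N(\fn)^{1/n}\fn^{-1},\ \N(\fn)^{1/n}\big).
\end{equation*}

The group $G_\fm$ is the quotient of the id\`ele class group by the diagonal copy of $\R_{>0}$ in $K_\R^\times$ and by the finite unit id\`eles congruent to $1$ modulo $\fm$. A character $\chi$ of $G_\fm$ is thus a unitary Hecke character of conductor dividing $\fm$, whose value at the ideal $\fn$ is $\chi([\fn])$. If $\chi\neq1$, then $\chi$ is not a power of the norm, so its $L$-function is entire.

\section{Sums over prime ideals}\label{S:primes}

The estimate in this section is standard (see \cite[Chapter 5]{IK}). We include its proof to make the uniformity visible. Let $\chi$ be a primitive Hecke character of conductor $\mathfrak f$ whose restriction to $K_\R^\times$ is
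\begin{equation*}
x\mapsto\prod_v|x_v|^{in_vt_v},\qquad\text{with } t_v\in\R \text{ and } \sum_vn_vt_v=0 .
\end{equation*}
Put $\delta_\chi=1$ if $\chi=1$ and $\delta_\chi=0$ otherwise, and let
\begin{equation*}
\mathcal L(\chi)=\log(D\N(\mathfrak f))+\sum_vn_v\log(3+|t_v|).
\end{equation*}
We write $\Lambda$ for the von Mangoldt function on ideals.

\begin{proposition}\label{P:grh}
Assume GRH. For $X\geq e$,
\begin{equation*}
\sum_{\N(\fn)\leq X}\Lambda(\fn)\chi(\fn)\Big(1-\frac{\N(\fn)}X\Big)=\delta_\chi\frac X2+O\big(X^{1/2}(\log X)\,\mathcal L(\chi)\big).
\end{equation*}
\end{proposition}

\begin{proof}
Let $\gamma(s)=\prod_v\Gamma_{K_v}(s+it_v)$ be the gamma factor, and let
\begin{equation*}
\xi(s)=(s(s-1))^{\delta_\chi}(D\N(\mathfrak f))^{s/2}\gamma(s)L(s,\chi).
\end{equation*}
This function is entire of order $1$. By its Hadamard factorization and functional equation, $\re\frac{\xi'}{\xi}(s)=\sum_\rho\re\frac1{s-\rho}$, the sum being over its zeros.

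For $u\in\R$ write $\mathcal L_u=\mathcal L(\chi)\log(3+|u|)$. Stirling's formula gives $\frac{\gamma'}{\gamma}(\sigma+iu)\ll\mathcal L_u$ for $\frac12\leq\sigma\leq2$, and the Euler product gives $\frac{L'}{L}(2+iu,\chi)\ll n$. It follows that
\begin{equation*}
\frac{\xi'}{\xi}(2+iu)\ll\mathcal L_u\qquad\text{and}\qquad\sum_\rho|2+iu-\rho|^{-2}\ll\mathcal L_u .
\end{equation*}
Let $\eta=1/\log X$, and let $s=\sigma+iu$ with $\frac12+\eta\leq\sigma\leq2$. Under GRH we have $|s-\rho|\geq\frac23\eta\,|2+iu-\rho|$ for every zero, so
\begin{equation*}
\frac{\xi'}{\xi}(s)-\frac{\xi'}{\xi}(2+iu)=\sum_\rho\frac{2-\sigma}{(s-\rho)(2+iu-\rho)}\ll\frac{\mathcal L_u}{\eta}.
\end{equation*}
Hence $-\frac{L'}{L}(s,\chi)-\frac{\delta_\chi}{s-1}$ is holomorphic and $O(\mathcal L_u/\eta)$ in this strip.

The sum to be estimated equals
\begin{equation*}
\frac1{2\pi i}\int_{\re s=2}-\frac{L'}{L}(s,\chi)\frac{X^s}{s(s+1)}\,ds.
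\end{equation*}
The term $\delta_\chi/(s-1)$ contributes $\delta_\chi X/2+O(1)$. For the remainder we move the contour to $\re s=\frac12+\eta$.
\end{proof}

\begin{lemma}\label{L:prime}
Assume GRH, and let $\ell\geq 2$ and $\alpha>0$. If $D$ is sufficiently large in terms of $\ell$ and $\alpha$, then for every $Q\geq D^\alpha$ there is a prime ideal $\fq\nmid\ell$ with $Q<\N(\fq)<3Q$.
\end{lemma}

\begin{proof}
Let $w(y)=\max(0,1-|y/Q-2|)$. Multiply the formula of Proposition \ref{P:grh} for $\chi=1$ by $X/Q$, and take its second difference at $X=Q,2Q,3Q$. This gives
\begin{equation*}
\sum_\fn\Lambda(\fn)w(\N(\fn))=Q+O(Q^{1/2}\log Q\log D).
\end{equation*}
Higher powers of primes contribute $O(nQ^{1/2}\log Q)$, and the primes dividing $\ell$ contribute at most $n\log\ell$. Since $n\ll\log D\leq\alpha^{-1}\log Q$, the remaining sum is positive for large $D$.
\end{proof}

\section{Short vectors and $\ell$-th powers}\label{S:short}

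For the rest of the paper we take $R'$ as in Lemma \ref{L:slice} and put $R=(1+1/n)R'$. Thus
\begin{equation}\label{E:R}
1\leq R\ll1,\qquad \omega(R')\gg b_nR^n/n,\qquad\omega(R)\leq b_nR^n .
\end{equation}
In this section $\fq$ is a prime ideal not dividing $\ell$. We set
\begin{equation*}
\fm=\fq^\ell,\qquad m=\N(\fm)^{1/n},\qquad\theta=\frac1{4\ell},
\end{equation*}
and we assume that $m>2R$.

\subsection{Rich lattices}

\begin{definition}
Let $\rho>0$. A lattice $L\in G$ is \emph{$\rho$-rich} if at least $\theta\N(\fm)$ of the classes in $L/\fm L$ contain a vector $y$ with $\|y\|\leq\rho$.
\end{definition}

It is a familiar fact that short representatives for $L/2L$ bound the covering radius of a lattice $L$, through binary expansions; see for example \cite{GMR}. We need a version that applies to a positive proportion of the classes and to a modulus that is not a rational integer. Let $P=m\,\fm^{-1}$, which is an element of $G$.

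\begin{proposition}\label{P:digits}
Let $L\in G$ and $j\geq1$. If $PL,P^2L,\dots,P^jL$ are all $\rho$-rich, then
\begin{equation*}
\theta^j\sqrt D\leq b_n\Big(\frac{\rho}{m-1}+\frac{\Delta}{m^j}\Big)^n .
\end{equation*}
\end{proposition}

\begin{proof}
Let $M_i=\fm^{-i}L=m^{-i}P^iL$, so that $\fm M_i=M_{i-1}$. By hypothesis, for $1\leq i\leq j$ there is a set $S_i\subset M_i$ of at least $\theta m^n$ vectors, distinct modulo $M_{i-1}$, each satisfying $\|s\|\leq\rho m^{-i}$.

The sums $s_1+\dots+s_j$ with $s_i\in S_i$ are distinct elements of $M_j$. Indeed, reduction modulo $M_{j-1}$ determines $s_j$, and one continues downwards. Each sum has length at most $\rho/(m-1)$.

By Lemma \ref{L:voronoi}, the lattice $M_j$ has a fundamental domain in the ball $\|x\|\leq\Delta m^{-j}$, and this domain has volume $m^{-nj}\sqrt D$. Its translates by the sums above are disjoint. They have total volume at least $\theta^j\sqrt D$ and lie in the ball of radius $\rho/(m-1)+\Delta m^{-j}$.
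\end{proof}

\subsection{The group of $\ell$-th powers}
Let $U=\{x\in K_\R:|x_v|=1\text{ for all }v\}$, and define
\begin{equation*}
H=[U]\cdot G_\fm^{\,\ell},
\end{equation*}
where $G_\fm^{\,\ell}$ is the subgroup of $\ell$-th powers. Every element of $K^1_\R$ is the product of an element of $U$ and an $\ell$-th power. So $H$ contains $[K_\R^1]$ and is an open subgroup of $G_\fm$. Its image in $\Cl_K$ is $\Cl_K^{\,\ell}$, which has index $|\Cl_K[\ell]|$. By (\ref{E:volG}),
\begin{equation}\label{E:index}
|\Cl_K[\ell]|\leq\frac{\N(\fm)\,\kappa_K\sqrt D}{\vol(H)} .
\end{equation}

Let $\overline H$ be the image of $H$ in $G$. Since $\fm=\fq^\ell$, the lattice $P$ is an $\ell$-th power in $G$, and so $P\in\overline H$.

\begin{lemma}\label{L:fibre}
Every fibre of $H\to\overline H$ has at least $2\theta\N(\fm)$ elements.
\end{lemma}

\begin{proof}
The kernel contains the $\ell$-th powers in $(\OK/\fm)^\times$. This group has order at least $\N(\fm)/2$. As $\fq\nmid\ell$, it is the product of a cyclic group and a group of order prime to $\ell$, so its $\ell$-th powers have index at most $\ell$.
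\end{proof}

\subsection{A test function}
Let $\mu$ be the Haar probability measure on $H$. For a character $\psi$ of $H$ we write $\widehat f(\psi)=\int_Hf\overline\psi\,d\mu$. If $\psi$ is trivial on $[U]$, then there are unique real numbers $\tau_v$ with $\sum_v n_v\tau_v=0$ such that
\begin{equation*}
\psi([x])=\prod_v|x_v|^{in_v\tau_v}\qquad\text{for all }x\in K_\R^1,
\end{equation*}
and we put $\tau(\psi)=\max_v|\tau_v|$. Finally, let
\begin{equation*}
\beta=\frac{b_nR^n}{\vol(H)} .
\end{equation*}

\begin{lemma}\label{L:test}
There is a continuous function $f\colon H\to[0,1]$, supported on $[\Omega(R)]$, with the following properties:
\begin{enumerate}
\item $\widehat f(1)\gg\beta/n$;
\item $\widehat f(\psi)=0$ unless $\psi$ is trivial on $[U]$;
\item $\sum_\psi(1+\tau(\psi)^2)\,|\widehat f(\psi)|^2\ll n^3\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $x\mapsto[x]$ is injective on $\Omega(R)$. If $[x]=[x']$, then $x-x'$ lies in the ideal lattice $x\fm$, which has norm $m^n$. By (\ref{E:amgm}) we have $\N(x-x')\leq(2R)^n<m^n$, so $x=x'$.

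Let $\phi$ be equal to $1$ on $[0,R']$, equal to $0$ on $[R,\infty)$, and linear in between. Put $f([x])=\phi(\|x\|)$ for $x\in\Omega(R)$, and $f=0$ elsewhere. By (\ref{E:R}), the function $f$ satisfies (1), and its support has $\mu$-measure at most $\beta$. It is invariant under $[U]$, which gives (2).

For each place $v$, let $y^{(v)}\in K_\R$ have component $1-n_v/n$ at $v$ and $-n_v/n$ at every other place. Then $s\mapsto[\exp(sy^{(v)})]$ is a one-parameter subgroup of $H$. The components of $y^{(v)}$ are at most $1$ in absolute value, so $f$ is Lipschitz along this subgroup with constant $R/(R-R')=n+1$. Its derivative in this direction has Fourier coefficients $in_v\tau_v\widehat f(\psi)$. Parseval's identity therefore gives
\begin{equation*}
\sum_\psi|\widehat f(\psi)|^2\leq\beta,\qquad\sum_\psi\tau_v^2\,|\widehat f(\psi)|^2\leq(n+1)^2\beta .
\end{equation*}
Summing over $v$ proves (3).
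\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

We now combine the two preceding sections. Fix $\ell\geq 2$ and $0<\eps<1$. In this section, implied constants may depend on $\ell$ and $\eps$ and on nothing else. There are only finitely many number fields of bounded discriminant, so we may assume that $D$ is large in terms of $\ell$ and $\eps$.

By Lemma \ref{L:prime} with $Q=((2R)^nD^\eps)^{1/\ell}$, there is a prime $\fq\nmid\ell$ such that $\fm=\fq^\ell$ satisfies
\begin{equation}\label{E:modulus}
(2R)^nD^\eps<\N(\fm)<3^\ell(2R)^nD^\eps .
\end{equation}
In particular $m>2R\Delta^\eps$, and Section \ref{S:short} applies. Choose an integer $j$, depending only on $\eps$, such that
\begin{equation*}
j\geq1/\eps\qquad\text{and}\qquad2^{-j}\leq1-(2/3)^\eps ,
\end{equation*}
and define $X$ by
\begin{equation}\label{E:X}
b_nX^\ell=\tfrac12\theta^j\sqrt D .
\end{equation}

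\begin{proposition}\label{P:beta}
We have $\beta\ll D^{2\eps}/X$.
\end{proposition}

\begin{proof}
Let $f$ be the function of Lemma \ref{L:test}. Since $\widehat f(1)\leq1$, we have $\beta\ll n\ll D^\eps$, which settles the case $X\leq D^\eps$. Assume from now on that $X>D^\eps$, and consider the function on $H$ given by
\begin{equation*}
F(g)=\sum_{\substack{\N(\fn)\leq X\\ \fq\nmid\fn}}\Lambda(\fn)\Big(1-\frac{\N(\fn)}X\Big)f\big(g[\fn]^{-\ell}\big).
\end{equation*}
Let $E\subset H$ be its zero set. We bound $\mu(E)$ from below and from above.

\medskip
\noindent\underline{The lower bound.}
Put $T=X^{\ell/n}\geq1$ and $\rho=RT$. Since $m-1\geq R\Delta^\eps$ and $\Delta\geq3/2$, our choice of $j$ gives
\begin{equation*}
\frac\rho{m-1}+\frac\Delta{m^j}\leq T\Delta^{-\eps}+2^{-j}\Delta^{1-\eps j}\leq(2/3)^\eps\,T+2^{-j}\leq T .
\end{equation*}
By (\ref{E:X}) we have $b_nT^n<\theta^j\sqrt D$. Proposition \ref{P:digits} thus shows that for every $L\in\overline H$, at least one of $PL,\dots,P^jL$ is not $\rho$-rich. As $P\in\overline H$, the lattices that are not $\rho$-rich make up a proportion at least $1/j$ of $\overline H$.

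Suppose that $F(g)\neq0$, where $g=(L,a)$. Then $g=[x][\fn]^\ell$ for some $x\in\Omega(R)$ and some integral ideal $\fn$ with $\N(\fn)\leq X$. Setting $y=x\N(\fn)^{\ell/n}$, we have $L=y\fn^{-\ell}$. So $y$ belongs to $L$, represents the class $a$, and satisfies $\|y\|\leq\rho$.

It follows that if $L$ is not $\rho$-rich, then fewer than $\theta\N(\fm)$ points above $L$ lie outside $E$. By Lemma \ref{L:fibre}, at least half of the fibre above $L$ lies in $E$. Hence
\begin{equation}\label{E:lower}
\mu(E)\geq\frac1{2j}.
\end{equation}

\medskip
\noindent\underline{The upper bound.}
Let $\psi$ be a character of $H$ that is trivial on $[U]$, and define a character of $G_\fm$ by $\chi(g)=\overline{\psi(g^\ell)}$. By the definition of $H$, we have $\chi=1$ only when $\psi=1$. Moreover $\widehat F(\psi)=\widehat f(\psi)S(\chi)$, where
\begin{equation*}
S(\chi)=\sum_{\substack{\N(\fn)\leq X\\ \fq\nmid\fn}}\Lambda(\fn)\chi([\fn])\Big(1-\frac{\N(\fn)}X\Big).
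\end{equation*}
All other Fourier coefficients of $F$ vanish, by part (2) of Lemma \ref{L:test}.

The character $\chi$ is of the form considered in Section \ref{S:primes}, with $t_v=-\ell\tau_v$ and conductor dividing $\fm$. From (\ref{E:R}), (\ref{E:modulus}) and $n\ll\log D$ we obtain $\mathcal L(\chi)\ll(1+\tau(\psi))\log D$. Omitting the powers of $\fq$ changes the sum in Proposition \ref{P:grh} by at most $\log X$, and $\log X\leq\log D$. Therefore
\begin{equation*}
S(\chi)=\delta_\chi\frac X2+O\big(X^{1/2}(\log D)^2(1+\tau(\psi))\big).
\end{equation*}
In particular $S(1)\geq X/4$, because $X>D^\eps$ and $D$ is large.

On $E$, the function $F-\widehat F(1)$ is equal to $-\widehat F(1)$. Parseval's identity and Lemma \ref{L:test} now give
\begin{equation*}
\mu(E)\Big(\frac{\beta X}{n}\Big)^2\ll\mu(E)\,\widehat F(1)^2\leq\sum_{\psi\neq1}|\widehat F(\psi)|^2\ll X(\log D)^4\,n^3\beta .
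\end{equation*}
Comparing with (\ref{E:lower}), we find that $\beta\ll n^5(\log D)^4/X\ll D^\eps/X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By (\ref{E:index}), (\ref{E:modulus}) and Proposition \ref{P:beta},
\begin{equation*}
|\Cl_K[\ell]|\leq\frac{\beta\N(\fm)}{b_nR^n}\,\kappa_K\sqrt D\ll\frac{2^n}{b_nX}\,\kappa_KD^{\frac12+3\eps}.
\end{equation*}
By (\ref{E:X}) we have $X\gg D^{1/(2\ell)}b_n^{-1/\ell}$. Thus
\begin{equation*}
|\Cl_K[\ell]|\ll2^nb_n^{-1+1/\ell}\,\kappa_KD^{\frac12-\frac1{2\ell}+3\eps},
\end{equation*}
and (\ref{E:ball}) gives $2^nb_n^{-1+1/\ell}\ll c_\ell^{\,n}\sqrt n\ll c_\ell^{\,n}D^\eps$. Replacing $\eps$ by $\eps/4$ proves the stated bound. Finally, $c_\ell\leq c_2<1$ because $2\pi e>16$.
\end{proof}

\section{Bounds in terms of the discriminant alone}\label{S:special}

It remains to estimate $\kappa_K$, for which we use the work of Tsfasman and Vl\u{a}du\c{t} \cite{TV}. For a prime power $q$, let $N_q(K)$ be the number of prime ideals of norm $q$. Every sequence of distinct number fields has a subsequence along which $N_q(K)$, for every $q$, and the numbers of real and of complex places all converge after division by $\log\sqrt D$. Along such a subsequence write
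\begin{equation*}
\phi_q=\lim\frac{N_q(K)}{\log\sqrt D},\qquad\phi_\infty=\lim\frac n{\log\sqrt D}.
\end{equation*}

\begin{theorem}[Tsfasman--Vl\u{a}du\c{t} \cite{TV}]\label{T:TV}
Assume GRH, and let $\gamma$ be Euler's constant. Then
\begin{equation*}
\lim\frac{\log\kappa_K}{\log\sqrt D}=\sum_q\phi_q\log\frac q{q-1}
\qquad\text{and}\qquad
\sum_q\phi_q\frac{\log q}{\sqrt q-1}+\frac{\gamma+\log8\pi}2\,\phi_\infty\leq1 .
\end{equation*}
\end{theorem}

Since $\gamma+\log8\pi>3.8$, the second statement includes the bound $n\leq(1/3.8+o(1))\log D$ as $D\to\infty$. For $\lambda>0$ define
\begin{equation*}
g_\lambda(q)=\log\frac q{q-1}-\frac{\lambda\log q}{\sqrt q-1},\qquad
A(\lambda)=\sum_{p\text{ prime}}\max\big(0,g_\lambda(p),g_\lambda(p^2),\dots\big)-1.9\lambda .
\end{equation*}
The inequality $\log\frac q{q-1}\leq\frac1{q-1}$ shows that
\begin{equation}\label{E:negative}
g_\lambda(q)\leq0\qquad\text{whenever}\qquad\lambda(\sqrt q+1)\log q\geq1 ,
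\end{equation}
so the sum defining $A(\lambda)$ is finite. The next lemma is a form of the linear programming argument of \cite{TV}.

\begin{lemma}\label{L:residue}
Assume GRH and fix $\lambda>0$. As $D\to\infty$ through all number fields,
\begin{equation*}
\log\kappa_K\leq A(\lambda)\,n+\big(\lambda/2+o(1)\big)\log D .
\end{equation*}
\end{lemma}

\begin{proof}
It is enough to argue along a subsequence as above. At most $n$ prime ideals lie above a rational prime $p$, so $\sum_{k\geq1}\phi_{p^k}\leq\phi_\infty$. Theorem \ref{T:TV} then gives
\begin{equation*}
\sum_q\phi_q\log\frac q{q-1}\leq\sum_q\phi_qg_\lambda(q)+\lambda(1-1.9\,\phi_\infty)\leq A(\lambda)\phi_\infty+\lambda. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:large}]
Apply Lemma \ref{L:residue} with $\lambda=\eps/2$. Since $n=\log D/\log\Delta$, we obtain $\kappa_K\leq D^{\eps/2}$ as soon as $\Delta$ is large. The first assertion follows from Theorem \ref{T:main}, applied with $\eps/4$ in place of $\eps$.

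Now let $K$ be abelian of conductor $N$. For each prime $p\mid N$, the characters of $\operatorname{Gal}(K/\Q)$ whose conductor divides $N/p$ form a proper subgroup. The conductor-discriminant formula therefore gives $\Delta\geq\sqrt N$, so only finitely many abelian fields have $\Delta<\Delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:absolute}]
We use two values of $\lambda$.

\medskip
\noindent\underline{The cases $\ell=2,3$.}
Take $\lambda=0.22$. Then $g_\lambda(2)<0.326$, $g_\lambda(3)<0.076$ and $g_\lambda(4)<0$, while (\ref{E:negative}) applies for $q\geq5$. Hence $A(\lambda)<0$, and $\kappa_K\leq D^{0.11+o(1)}$. The claims follow from Theorem \ref{T:main}, since $\frac14+0.11<0.37$ and $\frac13+0.11<0.45$.

\medskip
\noindent\underline{The cases $\ell=5,7$.}
Take $\lambda=0.13$. For $q=2,3,4,5,7$, the value of $g_\lambda(q)$ is less than
\begin{equation*}
0.4757,\qquad0.2104,\qquad0.1075,\qquad0.0539,\qquad0.0005
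\end{equation*}
respectively, and (\ref{E:negative}) applies for $q\geq8$. Hence $A(\lambda)<0.494$. We also have $\log c_5<-0.442$ and $\log c_7<-0.523$. Therefore
\begin{equation*}
c_5^{\,n}\kappa_K\leq e^{0.052n}D^{0.065+o(1)}\leq D^{0.079+o(1)}\qquad\text{and}\qquad c_7^{\,n}\kappa_K\leq D^{0.065+o(1)} .
\end{equation*}
As $\frac25+0.079<0.48$ and $\frac37+0.065<0.495$, Theorem \ref{T:main} completes the proof.
\end{proof}

\end{document}
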